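# The generalised parabolic Anderson model on Dirichlet spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the renormalised equation $\partial_tu=Lu+g(u)\xi$, with spatial white noise $\xi$ and nonlinear $g\in C_b^4$, for the generator $L$ of any conservative symmetric diffusion on a space of finite measure whose heat kernel is bounded by $Ct^{-d/2}$ with $d<8/3$. We use no gradient estimate, volume doubling or Hölder continuity of the heat kernel. The result covers singular examples such as the Menger sponge and Liouville Brownian motion. Scalar solutions are global and their regularisations converge uniformly at a polynomial rate. Systems are solved locally in time.

In place of Hölder spaces we use the conditional $p$-variation norms that Friz, Song, Zhang and Zhang introduced for rough BSDEs, computed along the diffusion. The main new estimate controls the bracket between the solution and the noise by time reversal and entropy dissipation.

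## 1. Introduction

Let $X$ be a symmetric diffusion on a space $E$ with invariant probability measure $\mu$, generator $L$, semigroup $P_t$ and heat kernel $\mathsf p_t$. For a white noise $\xi$ on $(E,\mu)$, we study the generalised parabolic Anderson model (gPAM)
$$\partial_tu=Lu+g(u)\xi,\qquad u(0)=u_0. \tag{1.1}$$
If $\mathsf p_t(x,x)\asymp t^{-d/2}$ with spectral dimension $d\ge2$, the product $g(u)\xi$ is ill defined. A solution then means a limit, as $\varepsilon\to0$, of the solutions of
$$\partial_tu^\varepsilon=Lu^\varepsilon+g(u^\varepsilon)\xi_\varepsilon-c_\varepsilon\,(Dg\,g)(u^\varepsilon),\qquad \xi_\varepsilon=P_\varepsilon\xi,\quad c_\varepsilon(x)=\int_0^1\mathsf p_{s+2\varepsilon}(x,x)\,ds. \tag{1.2}$$
On the flat two-dimensional torus, local convergence is one of the founding results of regularity structures [H] and paracontrolled calculus [GIP]. Global solutions in flat space were obtained by Chandra, Feltes and Weber [CFW] and by Shen, Zhu and Zhu [SZZ].

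The extensions to other geometries rely on an expansion of the solution beyond first order. Bailleul and Bernicot [BaB] assume Gaussian heat kernel bounds together with gradient estimates, and [DDD] treats smooth surfaces. For regular periodic coefficients, [CFX, HS] build the expansion from homogenisation correctors. No such expansion is available on fractals. There, the theories of [BC+, T] concern noise that is white in time and use stochastic integration. The closest work on singular equations is by Chen and Yang [CY], who treat additive noise in the Da Prato–Debussche regime. Their condition involves the Hölder exponent of the heat kernel, for which, as they point out, no general lower bound is known when $d\ge2$. To our knowledge, (1.1) with nonlinear $g$ has not been solved on any fractal of spectral dimension $d\ge2$.

We solve this problem under the single quantitative hypothesis
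$$\mathsf p_t(x,y)\le C_0t^{-d/2},\qquad t\le1,\qquad d<8/3. \tag{1.3}$$
Theorem 5.2 shows that, for scalar $u$ and $g\in C_b^4$, the solutions of (1.2) converge uniformly on $[0,T]\times E$ for every $T$, and uniformly over bounded sets of measurable initial data. The limit is a locally Lipschitz semiflow, and it is the same for all admissible spectral regularisations of the noise.

The method starts from an idea of Friz, Song, Zhang and Zhang [FSZZ]. The martingale part of a rough BSDE is implicit and has no known regularity. They therefore measure solutions by conditional moments of their $p$-variation, and observe that these norms improve themselves as BMO norms do. Nonlinear estimates then close without loss of integrability. Equation (1.1) presents the same difficulty: $u(t-s,X_s)$ solves a BSDE, and its martingale part represents the gradient of $u$, about which (1.3) gives no pointwise information.

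We now outline the estimates. Let $h$ be the high-frequency part of $(-L)^{-1}\xi$ and let $H=h(X)$. A Doss–Sussmann transformation $u=\Phi(h,v)$, as in [DF] and, for linear $g$, in [HL], leads to a BSDE for $V_s=v(t-s,X_s)$. Its drift consists of Young integrals, as in [DZ], against $\langle V\rangle$, the renormalised bracket $\langle H\rangle$, and $\langle H,V\rangle$. The last term is the main obstacle. The quadratic variation of $H$ diverges, and in Euclidean space one makes sense of $\nabla h\cdot\nabla v$ through the Hölder regularity of $\nabla v$. Instead, we prove that the conditional expectation of $\int k(X)\circ dV$ is essentially bounded by $\|k\|_\infty$. This uses time reversal, in the spirit of Lyons and Zheng [LZ], and the dissipation of entropy. An interpolation lemma converts it into a bound on the conditional $p/2$-variation of $\langle H,V\rangle$. Young's condition reads $p<3$, which corresponds to $d<8/3$.

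This is the range of first-order paracontrolled calculus, now reached without any smoothness of the geometry. Scaling suggests solvability for all $d<4$. We do not treat $d\ge8/3$, several noises, or diffusions with killing.

*Organization of Paper.* Section 2 fixes the setting. Section 3 develops the conditional variation estimates. Section 4 bounds regularised solutions in terms of a norm of the noise, and Section 5 estimates this norm and proves the main theorems. Appendix A states the classical inequalities that we quote.

*Mathematical Roadmap.* The energy inequality (Lemma 3.1) gives Young integration in conditional norms (Corollary 3.2) and the interpolation Lemma 3.3. The latter is used twice. With Proposition 3.6 it controls $\langle H,V\rangle$ (Proposition 3.7), and with a Gaussian computation it controls the renormalised $\langle H\rangle$ (Proposition 5.1). The first bound yields the local estimates of Proposition 4.3, which comparison makes global in Theorem 4.4. The second allows us to apply them to white noise.

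## 2. Preliminaries

### 2.1. Notations and Assumptions

**Assumption $(\mathbf A_X)$.** $E$ is a locally compact separable metric space with a Borel probability measure $\mu$. The process $X$ is a Hunt process on $E$ with continuous paths and infinite lifetime. It has a jointly measurable symmetric transition density $\mathsf p_t(x,y)$ with respect to $\mu$, which satisfies the Chapman–Kolmogorov equations everywhere and obeys (1.3) for some $d\in(2,8/3)$.

The restriction $d>2$ costs nothing, since (1.3) persists when $d$ increases.

**Assumption $(\mathbf A_g)$.** $g\in C_b^4(\mathbb R^m,\mathbb R^m)$.

Both assumptions are in force throughout.

- *Parameters.* Fix $p\in(2,3)$ with $1/p<1-d/4$, and put
$$r=\frac p2,\qquad \vartheta=\frac14\Big(1-\frac d4-\frac1p\Big),\qquad \alpha=\frac1p+2\vartheta,\qquad \beta=\alpha+\vartheta=1-\frac d4-\vartheta,\qquad \tau_n=2^{-n}.$$
Constants in $\lesssim$ depend only on $d,C_0,p,m$ and $\|g\|_{C_b^4}$. For functions on $E$, $\|\cdot\|_\infty$ is the supremum norm.

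- *The diffusion.* We write $\mathbf E^x$ for expectation when $X_0=x$, and $\mathbf E_s$ for conditional expectation given $\mathcal F_s$, in the augmented natural filtration. All martingales of this filtration have continuous versions, by Meyer's predictability theorem [Sh, §47]. Every process $f(t-s,X_s)$ that we meet is a martingale plus a continuous process, and we take its continuous version.

- *The domain.* We write $k\in\mathcal D$ if $k$ is bounded and Borel and $P_tk-k=\int_0^tP_sLk\,ds$ pointwise, for a bounded Borel function $Lk$. Then $k(X)-\int Lk(X)\,ds$ is a martingale. We set
$$|k|_\tau=\|k\|_\infty+\tau\|Lk\|_\infty .$$

- *Conditional norms.* For a continuous adapted process $Z$ on $[0,t]$ and $q\ge1$, let
$$[\![Z]\!]_q=\sup_{s\le t}\big\|\mathbf E_s\|Z\|_{q\text{-var};[s,t]}\big\|_\infty,\qquad \|Z\|_{\mathcal V}=\|Z\|_\infty+[\![Z]\!]_p .$$
For a semimartingale, let $\|Z\|_{\rm BMO}^2=\sup_s\|\mathbf E_s(\langle Z\rangle_t-\langle Z\rangle_s)\|_\infty$. A horizon $T\le1$ is always understood, and these norms include a supremum over $t\le T$ and over the starting point $x$. The Kunita–Watanabe inequality gives
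$$[\![\langle Z,Z'\rangle]\!]_1\le\|Z\|_{\rm BMO}\|Z'\|_{\rm BMO}. \tag{2.1}$$

### 2.2. Elements of Heat Kernel Analysis

We use two consequences of (1.3). For $t,\tau\in(0,1]$ and $q\ge1$,
$$\|P_tf\|_\infty\le(C_0t^{-d/2})^{1/q}\|f\|_{L^q(\mu)}, \tag{2.2}$$
$$\int_\tau^1\|\partial_s\mathsf p_s(x,\cdot)\|_{L^1(\mu)}\,ds\lesssim\tau^{-\vartheta}. \tag{2.3}$$
The first is Jensen's inequality. For the second, choose $q>1$ with $\frac d2(1-\frac1q)=\vartheta$. Then $\|\mathsf p_{s/2}(x,\cdot)\|_{L^q}\lesssim s^{-\vartheta}$, and (A.4) gives $\|LP_{s/2}\mathsf p_{s/2}(x,\cdot)\|_{L^q}\lesssim s^{-1-\vartheta}$.

## 3. Conditional Variation along the Diffusion

### 3.1. Energy Estimates and Interpolation

The first lemma is the case of [FSZZ, Lemma 3.2] that we need; see also [Lê].

**Lemma 3.1.** *If $[\![Z]\!]_q<\infty$, then $\mathbf E_s\|Z\|^2_{q\text{-var};[s,t]}\le2[\![Z]\!]_q^2$.*

*Proof.* The process $\Lambda_u=\|Z\|_{q\text{-var};[s,u]}$ is continuous, adapted and increasing, and $\Lambda_t-\Lambda_u\le\|Z\|_{q\text{-var};[u,t]}$. Hence the continuous process $\mathbf E_u\Lambda_t-\Lambda_u$ is bounded by $[\![Z]\!]_q$. Taking the optional projection in $\Lambda_t^2=2\int_s^t(\Lambda_t-\Lambda_u)\,d\Lambda_u$ gives $\mathbf E_s\Lambda_t^2\le2[\![Z]\!]_q\mathbf E_s\Lambda_t$. ∎

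**Corollary 3.2.** *For continuous adapted processes $F,\bar F,B$,*
$$\Big[\!\!\Big[\int F\,dB\Big]\!\!\Big]_r\lesssim\|F\|_{\mathcal V}[\![B]\!]_r. \tag{3.1}$$
*If $\varphi$ is of class $C_b^2$ on a convex set containing the values of $F$ and $\bar F$, then, with constants depending on $\|\varphi\|_{C_b^2}$,*
$$\|\varphi(F)\|_{\mathcal V}\lesssim1+[\![F]\!]_p,\qquad \|\varphi(F)-\varphi(\bar F)\|_{\mathcal V}\lesssim(1+[\![F]\!]_p+[\![\bar F]\!]_p)\|F-\bar F\|_{\mathcal V}. \tag{3.2}$$

*Proof.* For (3.1), take conditional expectations in (A.3) and apply Cauchy–Schwarz. Lemma 3.1 bounds the resulting second moments by first moments. The first bound in (3.2) is immediate. The second follows from the inequality for increments
$$|\delta(\varphi(F)-\varphi(\bar F))|\lesssim|\delta(F-\bar F)|+(|\delta F|+|\delta\bar F|)\|F-\bar F\|_\infty.\qquad∎$$

The next lemma shows that a large total variation is compensated by small conditional increments.

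**Lemma 3.3.** *Let $\delta>0$ and $\sigma\in(0,1]$. Let $C,J,Z$ be continuous adapted processes such that $M=C-J+Z$ is a martingale, $\|Z\|_\infty\lesssim\delta$ and $[\![C]\!]_1\lesssim\delta/\sigma$. Then*
$$[\![C]\!]_r\lesssim\delta\sigma^{-1/r}+[\![J]\!]_r .$$

*Proof.* Fix $s_0=s$. Let $s_{i+1}$ be the first time at which the total variation of $C$ since $s_i$ equals $\delta$, or $t$ if there is no such time. The number $\nu$ of nontrivial steps satisfies $\mathbf E_s\nu\lesssim1/\sigma$.

Let $\hat C$ equal $C_{s_i}$ on $[s_i,s_{i+1})$ and $C_t$ at $t$. The difference $C-\hat C$ is bounded by $\delta$ and has total variation at most $2\nu\delta$. Thus $\|C-\hat C\|^r_{r\text{-var}}\lesssim\nu\delta^r$.

The $r$-variation of $\hat C$ is that of the sequence $M_{s_i}+J_{s_i}-Z_{s_i}$. The last two terms contribute at most a constant times $\|J\|^r_{r\text{-var}}+\nu\delta^r$ to its $r$-th power. Each nontrivial increment of the discrete martingale $(M_{s_i})$ is $\lesssim\delta+|J_{s_{i+1}}-J_{s_i}|$. By (A.2), therefore,
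$$\mathbf E_s\|C\|^r_{r\text{-var};[s,t]}\lesssim\delta^r/\sigma+\mathbf E_s\|J\|^r_{r\text{-var};[s,t]}.$$
Lemma 3.1 and Jensen's inequality finish the proof. ∎

### 3.2. Estimates for Brackets

**Lemma 3.4.** *Let $k\in\mathcal D$, $K=k(X)$ and $\tau\in(0,1]$. Then $\mathbf E_s(\langle K\rangle_{s'}-\langle K\rangle_s)\le|k|_\tau^2$ whenever $0\le s'-s\le\tau$. Moreover,*
$$\|K\|_{\rm BMO}\lesssim\tau^{-1/2}|k|_\tau,\qquad\|K\|_{\mathcal V}\lesssim\tau^{-1/p}|k|_\tau .$$

*Proof.* Itô's formula for $K^2$ gives the first claim. Cut $[s,t]$ into at most $2/\tau$ intervals $I$ of length at most $\tau$. Summing over them gives the BMO bound.

In any partition of $[s,t]$, at most $2/\tau$ increments fail to lie in a single $I$. Hence
$$\|K\|^p_{p\text{-var};[s,t]}\le\sum_I\|K\|^p_{p\text{-var};I}+\frac2\tau(2\|k\|_\infty)^p.$$
On $I$, the increments of the martingale part and the total variation of the drift are at most $2|k|_\tau$. By (A.1), each summand has conditional expectation $\lesssim|k|_\tau^p$. ∎

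**Definition 3.5.** Let $\mathcal S_T$ be the space of bounded Borel functions $v$ on $[0,T]\times E$ with the following property. For every $t\le T$ and every starting point,
$$V_s=v(t-s,X_s)=V_0+M_s-A_s,\qquad s\in[0,t],$$
where $M$ is a continuous martingale and $A$ is continuous and adapted, with $A_0=0$ and $[\![A]\!]_1<\infty$. We set
$$\mathcal N(v)=\|v(0,\cdot)\|_\infty+[\![A]\!]_r.$$

We have $v(t,x)=\mathbf E^x[v(0,X_t)+A_t]$ and $M_t-M_s=V_t-V_s+A_t-A_s$. Thus Lemma 3.1, (A.1) and Doob's inequality give
$$\|v\|_\infty+\|V\|_{\rm BMO}+\|V\|_{\mathcal V}\lesssim\mathcal N(v). \tag{3.3}$$
For vector-valued $v$, the next two results apply to each component.

**Proposition 3.6.** *For $k\in\mathcal D$, $K=k(X)$, $v\in\mathcal S_T$ and $\tau\in(0,1]$,*
$$\Big|\mathbf E_s\int_s^tK\circ dV\Big|\lesssim\tau^{-\vartheta}|k|_\tau\,\mathcal N(v).$$

*Proof.* Let $\kappa=\|v\|_\infty+\|V\|_{\rm BMO}$, which we may assume is positive. By (3.3), $\kappa\lesssim\mathcal N(v)$.

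**Step 1.** Put $s'=(s+\tau)\wedge t$. Integration by parts gives
$$K\circ dV=d(KV)-V\,dK-\tfrac12d\langle K,V\rangle.$$
By Lemma 3.4, the integral over $[s,s']$ has conditional expectation $\lesssim|k|_\tau\kappa$. It remains to treat $[s',t]$ when $s'<t$.

**Step 2.** Divide $[s',t]$ by the points $s_j=s'+j\sigma$, $0\le j\le n$, where $\sigma\le\tau/2$. Write
$$P=P_\sigma,\qquad v_j=v(t-s_j,\cdot),\qquad\rho_j=\mathsf p_{\tau+j\sigma}(X_s,\cdot)\quad(j\ge-1).$$
By symmetry, $P\rho_j=\rho_{j+1}$. The martingale parts and the total variations of the drifts of $K$ and $V$ are square integrable. Therefore, as $n\to\infty$, the sums
$$\Sigma_n=\sum_j(K_{s_j}+K_{s_{j+1}})(V_{s_{j+1}}-V_{s_j})\quad\text{and}\quad\sum_j(V_{s_{j+1}}-V_{s_j})^2$$
converge in $L^1$ to $2\int_{s'}^tK\circ dV$ and $\langle V\rangle_t-\langle V\rangle_{s'}$, respectively.

Let $(\cdot,\cdot)$ be the inner product of $L^2(\mu)$. The Markov property and the symmetry of $P$ give
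$$\mathbf E_s\Sigma_n=\sum_{j=0}^{n-1}\Big\{(k,\rho_{j+1}v_{j+1})-(k,\rho_jv_j)+(k,\rho_jPv_{j+1})-(k,P(\rho_jv_j))\Big\}.$$
The first two terms telescope, and we shift the index in the third. Apart from four boundary terms, each at most $\|k\|_\infty\kappa$, this leaves
$$-\sum_{j=1}^{n-1}\Big(k,\;P\big((\rho_j-\rho_{j-2})v_j\big)+D_j\Big),\qquad D_j=P(\rho_{j-2}v_j)-P\rho_{j-2}\,Pv_j .$$
By (2.3), $\sum_j\|\rho_j-\rho_{j-2}\|_{L^1}\lesssim\tau^{-\vartheta}$. It therefore suffices to show that $\sum_j\|D_j\|_{L^1}\lesssim\tau^{-\vartheta}\kappa$ in the limit.

**Step 3.** The number $D_j(z)$ is a covariance under $P(z,\cdot)$. Apply (A.5) to $\rho_{j-2}$ and $f=\pm(v_j-Pv_j(z))/(2\kappa)$. We obtain
$$|D_j|\le2\kappa\big[P(\rho_{j-2}\log\rho_{j-2})-\rho_{j-1}\log\rho_{j-1}\big]+\frac{\rho_{j-1}}{2\kappa}\big[P(v_j^2)-(Pv_j)^2\big].$$
Integrate against the invariant measure $\mu$ and sum over $j$. The entropies telescope. A probability density with respect to $\mu$ has nonnegative entropy, so their total is at most $\log\|\rho_{-1}\|_\infty\lesssim\tau^{-\vartheta}$. Also,
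$$\int\rho_{j-1}\big[P(v_j^2)-(Pv_j)^2\big]\,d\mu\le\mathbf E_s(V_{s_j}-V_{s_{j-1}})^2.$$
Along a subsequence, the sum of the right-hand sides has upper limit at most $\kappa^2$ almost surely. This proves the required bound. ∎

**Proposition 3.7.** *In the same setting,*
$$[\![\langle K,V\rangle]\!]_r\lesssim\tau^{-1/p-\vartheta}|k|_\tau\,\mathcal N(v).$$

*Proof.* Put $C=\frac12\langle K,V\rangle$, $J=\int K\,dA$ and $\delta=\tau^{-\vartheta}|k|_\tau\mathcal N(v)$. Since $\int K\circ dV=\int K\,dM+C-J$, Proposition 3.6 shows that
$$Z_s=\mathbf E_s(C_t-J_t)-(C_s-J_s)$$
satisfies $\|Z\|_\infty\lesssim\delta$. By construction, $C-J+Z$ is a martingale. By (2.1), (3.1), (3.3) and Lemma 3.4,
$$[\![C]\!]_1\lesssim\delta\tau^{-1/2},\qquad[\![J]\!]_r\lesssim\tau^{-1/p}|k|_\tau\mathcal N(v).$$
Now apply Lemma 3.3 with $\sigma=\tau^{1/2}$. ∎

## 4. The Regularised Equation

In this section the noise is deterministic. A *driver* is a pair $\mathbf z=(\xi,c)$ of bounded Borel functions on $E$. The function
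$$F(x,u)=g(u)\xi(x)-c(x)(Dg\,g)(u)$$
is bounded and Lipschitz in $u$. Hence, for bounded Borel $u_0$, the equation
$$u(t)=P_tu_0+\int_0^tP_{t-s}F(\cdot,u(s))\,ds \tag{4.1}$$
has a unique solution that is bounded on finite time intervals. We seek estimates that do not involve $\|\xi\|_\infty$ or $\|c\|_\infty$.

### 4.1. The Transformed Equation

For $n,N\ge0$, define
$$h_n=\int_{\tau_{n+1}}^{\tau_n}P_s\xi\,ds,\qquad h^N=\int_0^{\tau_N}P_s\xi\,ds,\qquad H^N=h^N(X),\qquad Q^N=\tfrac12\langle H^N\rangle-\int_0^\cdot c(X_s)\,ds .$$
The functions $h_n$ and $h^N$ belong to $\mathcal D$, and $Lh^N=P_{\tau_N}\xi-\xi$. For two drivers, set
$$\mathfrak d(\mathbf z,\bar{\mathbf z})=\|P_1(\xi-\bar\xi)\|_\infty+\sup_n\tau_n^{-\alpha}|h_n-\bar h_n|_{\tau_n}+\sup_N\tau_N^{-\vartheta}[\![Q^N-\bar Q^N]\!]_r, \tag{4.2}$$
where the $N$-th term of the last supremum is computed with horizon $\tau_N^2$. This is a pseudometric. We write $|\mathbf z|=\mathfrak d(\mathbf z,0)$.

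**Lemma 4.1.** *Let $T=\tau_N^2$, $v\in\mathcal S_T$ and $B^0=\int(P_{\tau_N}\xi)(X_s)\,ds$. Then*
$$\|H^N\|_{\mathcal V}+[\![B^0]\!]_r+[\![Q^N]\!]_r\lesssim\tau_N^\vartheta|\mathbf z|,\qquad[\![\langle H^N,V\rangle]\!]_r\lesssim\tau_N^\vartheta|\mathbf z|\,\mathcal N(v).$$
*The differences of these objects for two drivers obey the same bounds, with $\mathfrak d(\mathbf z,\bar{\mathbf z})$ in place of $|\mathbf z|$.*

*Proof.* Write $h^N=\sum_{N\le n<N'}h_n+h^{N'}$. Apply Lemma 3.4 and Proposition 3.7 to $h_n$ with $\tau=\tau_n$, and sum, using $\alpha-1/p-\vartheta=\vartheta$. The remainder contributes nothing as $N'\to\infty$, because $|h^{N'}|_{\tau_{N'}}\le3\tau_{N'}\|\xi\|_\infty$.

Next, $P_{\tau_N}\xi=P_1\xi-\sum_{n<N}Lh_n$ is $\lesssim\tau_N^{-1}|\mathbf z|$, which bounds $B^0$. The bound on $Q^N$ is part of (4.2). All objects other than $Q^N$ are linear in $\xi$, so differences are treated identically. ∎

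Let $\Phi$ be the flow of $g$, so that $\partial_a\Phi(a,v)=g(\Phi(a,v))$ and $\Phi(0,v)=v$. Define
$$\varphi_0=g(v),\qquad\varphi_1=\Phi_v^{-1}(Dg\,g)(\Phi),\qquad\varphi_2=\Phi_v^{-1}Dg(\Phi)\Phi_v,\qquad\varphi_3=\tfrac1{2a}\Phi_v^{-1}\Phi_{vv}.$$
Since $a^{-1}\Phi_{vv}(a,v)=\int_0^1\partial_v^2[g(\Phi)](sa,v)\,ds$, all four functions have $C_b^2$ norm $\lesssim1$ on $[-1,1]\times\mathbb R^m$.

**Lemma 4.2.** *Fix $N$, write $H=H^N$, and let $v(t,x)=\Phi(-h^N(x),u(t,x))$. Then $v\in\mathcal S_T$ for $T\le1$, and its drift is*
$$A=\sum_{i=0}^3\int\varphi_i(H,V)\,dB^i,\qquad B^1=Q^N,\quad B^2=\langle H,V\rangle,\quad B^3=\int H\,d\langle V\rangle. \tag{4.3}$$

*Proof.* By (4.1), $Y_s=u(t-s,X_s)$ is a bounded martingale minus $\int F(X,Y)\,ds$. Itô's formula for $V=\Phi(-H,Y)$ expresses $A$ through bounded integrands against $ds$ and the brackets of $H$ and $Y$. Thus $[\![A]\!]_1<\infty$ by (2.1).

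Now apply Itô's formula to $Y=\Phi(H,V)$ and compare the parts of finite variation:
$$\Phi_v\,dA=g(Y)(Lh^N+\xi)(X)\,ds+(Dg\,g)(Y)\,dQ^N+Dg(Y)\Phi_v\,d\langle H,V\rangle+\tfrac12\Phi_{vv}\,d\langle V\rangle .$$
A flow preserves its own vector field, so $\Phi_v^{-1}g(\Phi)=g(v)$. This gives (4.3). ∎

### 4.2. The *a priori* Estimate and Stability

**Proposition 4.3.** *There is $c_*\in(0,1]$, depending only on the parameters in $\lesssim$, with the following property. Let $R,U\ge1$, and let $N$ satisfy $R\tau_N^\vartheta U^3\le c_*$. If $|\mathbf z|,|\bar{\mathbf z}|\le R$ and $\|u_0\|_\infty,\|\bar u_0\|_\infty\le U$, then for $t\le\tau_N^2$,*
$$\|u(t)-P_tu_0\|_\infty\lesssim R\tau_N^\vartheta U^3, \tag{4.4}$$
$$\|u(t)-\bar u(t)\|_\infty\lesssim\|u_0-\bar u_0\|_\infty+U^3\,\mathfrak d(\mathbf z,\bar{\mathbf z}). \tag{4.5}$$

*Proof.* Put $T=\tau_N^2$ and $\eta=R\tau_N^\vartheta$. For small $c_*$, Lemma 4.1 gives $\|H\|_{\mathcal V},\|\bar H\|_{\mathcal V}\le1$.

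**Step 1.** Let $a=[\![A]\!]_r$. Since $\|u-v\|_\infty\lesssim\eta$, we have $\mathcal N(v)\lesssim U+a$. Lemma 4.1, (2.1) and (3.3) give $[\![B^i]\!]_r\lesssim\eta(U+a)^2$ for all $i$. By (3.2) and (3.3), $\|\varphi_i(H,V)\|_{\mathcal V}\lesssim U+a$. Thus (3.1) and (4.3) yield
$$a\le C_1\eta(U+a)^3 .$$
If $27C_1c_*\le1$, it follows that
$$a\le2\quad\Longrightarrow\quad a\le27C_1\eta U^3\le1. \tag{4.6}$$

**Step 2.** For $\theta\in[0,1]$, the driver $(\theta\xi,\theta^2c)$ also has size at most $R$. So (4.6) holds for the corresponding number $a(\theta)$, and $a(0)=0$.

The function $a(\theta)$ is continuous. To see this we may let constants depend on $\|\xi\|_\infty$ and $\|c\|_\infty$. By Gronwall's lemma, $Y^\theta-Y^{\theta'}$ and its drift are $O(|\theta-\theta'|)$ in the supremum norm. Hence $\|Y^\theta-Y^{\theta'}\|_{\rm BMO}=O(|\theta-\theta'|)$. Itô's formula for $\Phi(-\theta H,Y^\theta)$ and (2.1) then give $[\![A^\theta-A^{\theta'}]\!]_1=O(|\theta-\theta'|)$.

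By continuity and (4.6), $a(1)\lesssim\eta U^3$ and $\mathcal N(v)\lesssim U$. Estimate (4.4) follows from $v(t,x)-P_tv(0,\cdot)(x)=\mathbf E^xA_t$ and $\|u-v\|_\infty\lesssim\eta$.

**Step 3.** Let $D=\mathcal N(v-\bar v)$, which is finite, and $\Delta=\mathfrak d(\mathbf z,\bar{\mathbf z})$. We decompose
$$B^2-\bar B^2=\langle H-\bar H,V\rangle+\langle\bar H,V-\bar V\rangle,$$
$$B^3-\bar B^3=\int(H-\bar H)\,d\langle V\rangle+\int\bar H\,d\big(\langle V-\bar V,V\rangle+\langle\bar V,V-\bar V\rangle\big).$$
The estimates used in Step 1 now give, for every $i$,
$$[\![B^i-\bar B^i]\!]_r\lesssim U^2\Delta+U\eta D,\qquad\|\varphi_i(H,V)-\varphi_i(\bar H,\bar V)\|_{\mathcal V}\lesssim U(\Delta+D).$$
Also $\|(v-\bar v)(0,\cdot)\|_\infty\lesssim\|u_0-\bar u_0\|_\infty+\Delta$. Therefore, by (3.1),
$$D\lesssim\|u_0-\bar u_0\|_\infty+U^3\Delta+\eta U^3D .$$
For small $c_*$ the last term is absorbed. Since $\|u-\bar u\|_\infty\lesssim D+\Delta$, we obtain (4.5). ∎

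### 4.3. Comparison and Global Bounds

For scalar equations we compare with solutions started from constants. This parallels the comparison with deterministic RDEs in [FSZZ, Section 4.2]. For gPAM, comparison with the zeros of $g$ was used in [CFG].

**Theorem 4.4.** *Let $m=1$, $R\ge1$ and $|\mathbf z|,|\bar{\mathbf z}|\le R$. For all $t\ge0$,*
$$\|u(t)\|_\infty\le\|u_0\|_\infty+CR^{2/\vartheta}(1+t), \tag{4.7}$$
*with $C\lesssim1$. There is a nondecreasing function $\mathcal C$, depending only on the parameters in $\lesssim$, such that for $\|u_0\|_\infty,\|\bar u_0\|_\infty\le U$ and every $T$,*
$$\sup_{t\le T}\|u(t)-\bar u(t)\|_\infty\le\mathcal C(R,U,T)\big(\|u_0-\bar u_0\|_\infty+\mathfrak d(\mathbf z,\bar{\mathbf z})\big). \tag{4.8}$$

*Proof.* The solution map of (4.1) preserves order. Indeed, replace $P_t$ by $e^{-\lambda t}P_t$ and $F$ by $F+\lambda u$, with $\lambda$ at least the Lipschitz constant of $F$. Picard iteration is then monotone.

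If $u_0$ is a constant $\ell$, then $u-\ell$ solves (4.1) with zero initial datum and coefficient $g(\ell+\cdot)$. This coefficient has the same $C_b^4$ norm as $g$. By (4.4) with $U=1$, we have $|u-\ell|\lesssim1$ up to a time $T_0\gtrsim R^{-2/\vartheta}$, uniformly in $\ell$.

For general $u_0$, compare with $\ell=\pm\|u_0\|_\infty$ and iterate over intervals of length $T_0$. This gives (4.7). With (4.7) in hand, Proposition 4.3 applies on consecutive intervals whose common length depends only on $(R,U,T)$. Iterating (4.5) gives (4.8). ∎

## 5. White Noise

By (1.3), $P_t$ is Hilbert–Schmidt. Let $(e_j)$ be an orthonormal eigenbasis, with $Le_j=-\lambda_je_j$ and versions chosen so that $P_te_j=e^{-t\lambda_j}e_j$ pointwise. Then
$$\sum_je^{-t\lambda_j}e_j(x)^2=\mathsf p_t(x,x)\le C_0t^{-d/2},\qquad t\le1. \tag{5.1}$$
White noise is the formal series $\xi=\sum_j\gamma_je_j$, where the $\gamma_j$ are independent standard Gaussians on $(\Omega,\mathbb P)$.

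A *multiplier* is an exponentially decaying Borel function $w:[0,\infty)\to\mathbb R$. It defines the driver $\mathbf z_w=(\xi_w,c_w)$, where
$$\xi_w=\sum_jw(\lambda_j)\gamma_je_j,\qquad c_w=\sum_jw(\lambda_j)^2e_j^2\int_0^1e^{-s\lambda_j}\,ds .$$
By (5.1) and Cauchy–Schwarz, these series converge uniformly, almost surely. The choice $w(\lambda)=e^{-\varepsilon\lambda}$ gives (1.2). We put
$$\|w\|_*=\sup_\lambda|w(\lambda)|(1+\lambda)^{-\vartheta}.$$
Below, an $L^q(\Omega)$ bound on a supremum means such a bound on a measurable majorant.

### 5.1. Stochastic Estimates

**Proposition 5.1.** *For all multipliers $w,\bar w$ and all $q<\infty$,*
$$\|\mathfrak d(\mathbf z_w,\mathbf z_{\bar w})\|_{L^q(\Omega)}\lesssim_q\|w-\bar w\|_*(1+\|w\|_*+\|\bar w\|_*).$$

*Proof.* The first two terms of (4.2) involve objects linear in $w$. The process $Q^N$ is the diagonal of the symmetric bilinear expression $Q^N[w,w']$, obtained by replacing $w^2$ with $ww'$ in $c_w$ and $\langle H^N\rangle$ with $\langle H^N,H'^N\rangle$. Primes refer to $w'$. We have
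$$Q^N[w,w]-Q^N[\bar w,\bar w]=Q^N[w-\bar w,w+\bar w].$$
It therefore suffices to bound the linear and bilinear objects when $\|w\|_*,\|w'\|_*\le1$. We may take $q$ as large as we wish.

**Step 1: the linear terms.** We have $h_n=\sum_j\psi_n(\lambda_j)\gamma_je_j$, where $\psi_n(\lambda)=w(\lambda)\int_{\tau_{n+1}}^{\tau_n}e^{-s\lambda}ds$. This function satisfies
$$|\psi_n(\lambda)|(1+\tau_n\lambda)\lesssim\tau_n^{1-\vartheta}e^{-\tau_n\lambda/4}. \tag{5.2}$$
By (5.1), it follows that
$$\sum_j\psi_n(\lambda_j)^2(1+\tau_n\lambda_j)^2e^{\tau_n\lambda_j/4}e_j(x)^2\lesssim\tau_n^{2\beta}. \tag{5.3}$$
Thus $h_n$ and $\tau_nLh_n$ are images under $P_{\tau_n/8}$ of centred Gaussian fields with pointwise variance $\lesssim\tau_n^{2\beta}$. By (2.2),
$$\big\||h_n|_{\tau_n}\big\|_{L^q(\Omega)}\lesssim_q\tau_n^{\beta-d/(2q)}. \tag{5.4}$$
Since $\beta>\alpha$, the variable $\sup_n\tau_n^{-\alpha}|h_n|_{\tau_n}$ has all moments. The same argument applies to $\|P_1\xi_w\|_\infty$.

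**Step 2: the quadratic terms at a point.** Define
$$c_{nl}=\sum_j\lambda_j\psi_n(\lambda_j)\psi'_l(\lambda_j)e_j^2,\qquad Q^{nl}=\tfrac12\langle h_n(X),h_l'(X)\rangle-\int_0^\cdot c_{nl}(X_s)\,ds,\qquad\Pi_t(x)=\mathbf E^xQ^{nl}_t .$$
By symmetry we may assume $n\ge l$. By (5.3), $\|c_{nl}\|_\infty\lesssim(\tau_n\tau_l)^{\beta-1/2}$.

For fixed $t\le1$ and $x$, consider the positive semidefinite form on $\mathcal D$
$$\mathcal B(f,f')=\tfrac12\mathbf E^x\langle f(X),f'(X)\rangle_t=\tfrac12\Big[(P_t-I)(ff')-\int_0^tP_s(fLf'+f'Lf)\,ds\Big](x).$$
Then $\Pi_t(x)=\mathcal B(h_n,h_l')-\int_0^tP_sc_{nl}(x)\,ds$. Since $\mathbb E[h_nLh_l']=\mathbb E[h_l'Lh_n]=-c_{nl}$, we obtain
$$|\mathbb E\Pi_t|=\tfrac12\big|(P_t-I)\mathbb E[h_nh_l']\big|\lesssim(\tau_n\tau_l)^\beta.$$

To estimate the variance, put $f_i=\psi_n(\lambda_i)e_i$ and $f_j'=\psi'_l(\lambda_j)e_j$. Duality in $\ell^2$ and Cauchy–Schwarz for $\mathcal B$ give
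$$\operatorname{Var}\Pi_t(x)\le2\sum_{i,j}\mathcal B(f_i,f'_j)^2\le2\sup_f\mathcal B(f,f)\sum_j\mathcal B(f'_j,f'_j),$$
where $f$ ranges over finite sums $\sum a_if_i$ with $\sum a_i^2\le1$. By (5.3), the sum over $j$ is $\lesssim\tau_l^{2\beta}(1+t/\tau_l)$.

For such $f$, (5.2) and (5.3) give $|f|_{\tau_n}\lesssim\tau_n^\beta$ and $\|fLf\|_{L^1}\lesssim\tau_n^{1-2\vartheta}$. Split the time integral in $\mathcal B$ at $\tau_n$ and use (2.2) with $q=1$ on the later part. As $d>2$,
$$\mathcal B(f,f)\lesssim\tau_n^{2\beta}+\tau_n^{1-2\vartheta}\int_{\tau_n}^1s^{-d/2}\,ds\lesssim\tau_n^{2\beta}.$$
Moments in the second Wiener chaos are equivalent, so
$$\|\Pi_t(x)\|_{L^q(\Omega)}\lesssim_q(\tau_n\tau_l)^\beta(1+t/\tau_l)^{1/2}. \tag{5.5}$$

**Step 3: uniformity in $(t,x)$.** The formula for $\mathcal B$ and Itô's product rule show that
$$\Pi_{s+t}=\Pi_s+P_s\Pi_t,\qquad\mathbf E_s(Q^{nl}_{s+t}-Q^{nl}_s)=\Pi_t(X_s). \tag{5.6}$$
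For $t\le\tau_n$, Lemma 3.4 gives $\|\Pi_t\|_\infty\lesssim|h_n|_{\tau_n}|h'_l|_{\tau_l}+(\tau_n\tau_l)^\beta$. For $t=(i+1)\tau_n+\sigma\le1$ with $0\le\sigma<\tau_n$, we have
$$\Pi_t=\Pi_{\tau_n}+P_{\tau_n}\Pi_{i\tau_n}+P_{(i+1)\tau_n}\Pi_\sigma .$$
Apply (2.2) and (5.5) to the middle term, and sum $q$-th moments over the at most $\tau_n^{-1}$ values of $i$. Together with (5.4), this gives
$$\Big\|\sup_{t\le1}(1+t/\tau_l)^{-1/2}\|\Pi_t\|_\infty\Big\|_{L^q(\Omega)}\lesssim_q(\tau_n\tau_l)^\beta\tau_n^{-(1+d/2)/q}.$$
After division by $(\tau_n\tau_l)^\alpha$, these bounds are summable over $n\ge l$ for large $q$. Using also (2.1) and Lemma 3.4, we find one random variable $\Xi$, with all moments bounded uniformly in $w,w'$, such that
$$\|\Pi_t\|_\infty\le\delta(1+t/\tau_l)^{1/2},\qquad[\![Q^{nl}]\!]_1\le\delta(\tau_n\tau_l)^{-1/2},\qquad\delta:=\Xi(\tau_n\tau_l)^\alpha, \tag{5.7}$$
for all $n\ge l$ and $t\le1$.

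**Step 4: conditional variation.** For $0\le i\le l$, let
$$J^i=\tau_i^{-1}\int_0^\cdot\Pi_{\tau_i}(X_s)\,ds,\qquad z_i=\tau_i^{-1}\int_0^{\tau_i}\Pi_s\,ds,\qquad\delta_i=\delta(\tau_i/\tau_l)^{1/2}.$$
By (5.7), $\|z_i\|_\infty\lesssim\delta_i$ and $[\![J^i]\!]_1\lesssim\delta_i/\tau_i$. By (5.6),
$$\mathbf E^xJ^i_t=\tau_i^{-1}\int_0^t(\Pi_{s+\tau_i}-\Pi_s)(x)\,ds=(\Pi_t+P_tz_i-z_i)(x).$$
Hence $Q^{nl}-J^i+z_i(X)$ is a martingale, and so is $J^i-J^{i-1}+(z_{i-1}-z_i)(X)$.

Lemma 3.3, applied to the latter with $J=0$ and $\sigma=\tau_i$, gives $[\![J^i-J^{i-1}]\!]_r\lesssim\delta_i\tau_i^{-1/r}$. Since $1/r>1/2$ and $[\![J^0]\!]_r\lesssim\delta_0$, summation yields $[\![J^l]\!]_r\lesssim\delta\tau_l^{-2/p}$.

Apply Lemma 3.3 again, with $C=Q^{nl}$, $J=J^l$ and $\sigma=(\tau_n\tau_l)^{1/2}$. As $\tau_n\le\tau_l$, we get
$$[\![Q^{nl}]\!]_r\lesssim\delta(\tau_n\tau_l)^{-1/p}=\Xi(\tau_n\tau_l)^{2\vartheta}. \tag{5.8}$$

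**Step 5: summation.** Let $G_N(\lambda)=\int_0^{\tau_N}e^{-s\lambda}ds$, so that $\lambda G_N=1-e^{-\tau_N\lambda}$. Then
$$Q^N[w,w']=\sum_{n,l\ge N}Q^{nl}-\int_0^\cdot b_N(X_s)\,ds,$$
where
$$b_N=\sum_j\big(ww'(G_0-\lambda G_N^2)\big)(\lambda_j)\,e_j^2=\sum_j(ww')(\lambda_j)\,e_j^2\Big(\int_{\tau_N}^1+\int_{\tau_N}^{2\tau_N}\Big)e^{-s\lambda_j}\,ds .$$
The square partial sums over $n,l<N'$ converge in $[\![\cdot]\!]_1$. Indeed, $\|H^{N'}\|_{\rm BMO}\lesssim\tau_{N'}^{1/2}\|\xi_w\|_\infty$, and the corresponding sums of $c_{nl}$ converge uniformly.

By (5.1), $\|b_N\|_\infty\lesssim\int_{\tau_N}^2s^{-d/2-2\vartheta}ds\lesssim\tau_N^{-1}$. With horizon $\tau_N^2$, (5.8) therefore gives
$$[\![Q^N[w,w']]\!]_r\lesssim\Xi\tau_N^{4\vartheta}+\tau_N.$$
This bounds the last term of (4.2) and completes the proof. ∎

### 5.2. Well-posedness

Call a Borel function $\chi$ *admissible* if $|\chi(\lambda)|\le C_\chi e^{-\lambda}$ and $|\chi(\lambda)-1|\le C_\chi\lambda$. Examples are $e^{-\lambda}$, which gives (1.2), and the spectral cut-off $\mathbf 1_{[0,1]}$. Let $u^\varepsilon$ solve (4.1) with the driver $\mathbf z^\varepsilon$ associated with $w=\chi(\varepsilon\,\cdot)$.

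**Theorem 5.2.** *Assume $(\mathbf A_X)$ and $(\mathbf A_g)$ with $m=1$. There is a random family $(S_t)_{t\ge0}$ of maps on the bounded Borel functions on $E$ with the following properties.*

1. *For each admissible $\chi$ there are random variables $R_\varepsilon$, $\varepsilon\in(0,1]$, with $\sup_\varepsilon\mathbb ER_\varepsilon^q<\infty$ for all $q$. For each $\varepsilon$, almost surely, for all $T$ and $U$,*
$$\sup_{\|u_0\|_\infty\le U}\ \sup_{t\le T}\|u^\varepsilon(t)-S_tu_0\|_\infty\le\varepsilon^\vartheta R_\varepsilon\,\mathcal C(R_\varepsilon,U,T).$$
*In particular, $u^\varepsilon$ converges uniformly in probability to a limit that does not depend on $\chi$.*

2. *Almost surely, $S_{t+s}=S_tS_s$, and the maps $S_t$ preserve order and are Lipschitz on bounded sets, locally uniformly in $t$. Moreover, $\|S_tu_0-P_tu_0\|_\infty\to0$ as $t\to0$.*

3. *There is a random variable $R'$ with all moments finite such that $\|S_tu_0\|_\infty\le\|u_0\|_\infty+R'(1+t)$ for all $t$ and $u_0$.*

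*Proof.* For admissible $\chi$ we have $\|\chi(\varepsilon\,\cdot)\|_*\lesssim_\chi1$ and $\|\chi(\varepsilon\,\cdot)-1\|_*\lesssim_\chi\varepsilon^\vartheta$. Let $\mathbf z_k$ be the driver associated with $w(\lambda)=e^{-\tau_k\lambda}$. By Proposition 5.1,
$$R_*=1+|\mathbf z_0|+\sum_k\mathfrak d(\mathbf z_k,\mathbf z_{k+1})$$
has all moments, and it dominates every $|\mathbf z_k|$.

By (4.8), the solutions driven by $\mathbf z_k$ almost surely form a Cauchy sequence, uniformly for $t\le T$ and $\|u_0\|_\infty\le U$. Define $S_tu_0$ as their limit. The semigroup and order properties pass to the limit, as do (4.4), (4.7) and (4.8). This proves assertions 2 and 3; for the behaviour at $t=0$, let $N\to\infty$ in (4.4).

For $\tau_{k+1}<\varepsilon\le\tau_k$, put
$$\Delta_\varepsilon=\mathfrak d(\mathbf z^\varepsilon,\mathbf z_k)+\sum_{j\ge k}\mathfrak d(\mathbf z_j,\mathbf z_{j+1}),\qquad R_\varepsilon=R_*+\varepsilon^{-\vartheta}\Delta_\varepsilon .$$
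Proposition 5.1 gives $\|\Delta_\varepsilon\|_{L^q(\Omega)}\lesssim_{q,\chi}\varepsilon^\vartheta$. We also have $|\mathbf z^\varepsilon|\le R_\varepsilon$ and $\mathfrak d(\mathbf z^\varepsilon,\mathbf z_j)\le\Delta_\varepsilon$ for $j\ge k$. Apply (4.8) to $\mathbf z^\varepsilon$ and $\mathbf z_j$, and let $j\to\infty$ to obtain assertion 1. ∎

### 5.3. The Multidimensional Case

Only Theorem 4.4 uses $m=1$. For $R,U\ge1$, let $T(R,U)=\tau_N^2$, where $N$ is the least integer with $R\tau_N^\vartheta U^3\le c_*$. Thus $T(R,U)\gtrsim(RU^3)^{-2/\vartheta}$.

**Theorem 5.3.** *Let $m\ge1$ and $U\ge1$. Almost surely, for every $u_0$ with $\|u_0\|_\infty\le U$, the solutions driven by $\mathbf z_k$ converge uniformly on $[0,T(R_*,U)]\times E$ to a limit $u$, which depends on $u_0$ in a Lipschitz manner. For each admissible $\chi$ and each $\varepsilon\in(0,1]$, almost surely,*
$$\sup_{t\le T(R_\varepsilon,U)}\|u^\varepsilon(t)-u(t)\|_\infty\lesssim\varepsilon^\vartheta R_\varepsilon U^3 .$$

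*Proof.* Repeat the proof of Theorem 5.2 with (4.5) in place of (4.8). ∎

### 5.4. Examples

Each of the following diffusions satisfies $(\mathbf A_X)$, with its reference measure normalised to mass one.

- *The Menger sponge.* Brownian motion on the sponge has $\mathsf p_t(x,x)\asymp t^{-d_s/2}$ for $t\le1$, where $d_s=2\log20/\log(20\varrho)$ and $\varrho$ is the resistance factor [BB]. Shorting and cutting give $\frac12\le\varrho\le\frac34$, so $2.21<d_s<2.61$. The counterterm diverges polynomially, as $c_\varepsilon\asymp\varepsilon^{1-d_s/2}$. Every other generalised Sierpiński carpet with $d_s<8/3$ is covered as well.

- *Products.* Spectral dimensions add under products. By [BP], the product of the Sierpiński gasket and a circle has $d=1+2\log3/\log5\approx2.37$.

- *Liouville Brownian motion on the torus.* For almost every realisation of the subcritical Liouville measure, (1.3) holds with every $d>2$ [MRVZ]. Theorem 5.2 then applies to an independent white noise with respect to that measure.

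On the flat two-dimensional torus, $c_\varepsilon$ is constant and (1.2) is the usual approximation, so the limit is the solution of [H, GIP].

## Appendix A. Auxiliary Results

**Variation of martingales** [Lép, PX]; see also [FZ] for (A.1). For a continuous martingale $M$, $p>2$ and $q\ge1$,
$$\mathbf E\|M\|^q_{p\text{-var}}\le C_{p,q}\,\mathbf E\sup_u|M_u-M_0|^q. \tag{A.1}$$
For a discrete martingale and $1\le r<2$,
$$\mathbf E\|M\|^r_{r\text{-var}}\le C_r\sum_i\mathbf E|M_{i+1}-M_i|^r. \tag{A.2}$$
The conditional versions follow on multiplying the increments after time $s$ by the indicator of a set in $\mathcal F_s$.

**Young's inequality** [FV, Theorem 6.8]. For continuous paths and $1/p+1/r>1$,
$$\Big\|\int F\,dB\Big\|_{r\text{-var}}\le C_{p,r}\big(\|F\|_\infty+\|F\|_{p\text{-var}}\big)\|B\|_{r\text{-var}}. \tag{A.3}$$

**Analyticity** [St, Chapter III]. A symmetric Markov semigroup is bounded analytic on $L^q$ for $1<q<\infty$, and
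$$\|LP_s\|_{L^q\to L^q}\le C_q/s. \tag{A.4}$$

**Entropy inequality.** Let $\pi$ be a probability measure and $\rho\ge0$ a bounded function with mean $\bar\rho$. If $|f|\le1$ and $\int f\,d\pi=0$, then
$$\int\rho f\,d\pi\le\int\rho\log\rho\,d\pi-\bar\rho\log\bar\rho+\bar\rho\int f^2\,d\pi. \tag{A.5}$$
This is the variational inequality for relative entropy, combined with $e^f\le1+f+f^2$.
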